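\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cA}{\mathcal A}
\newcommand{\Xns}{X_{\mathrm{ns}}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{Quartic hypersurfaces in twenty-three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-singular quartic hypersurface over $\Q$ of dimension at least $21$. We prove that $X$ satisfies the Hasse principle, weak approximation and the asymptotic formula conjectured by Manin. Singular hypersurfaces are also treated.
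\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n-1}_\Q$ be the hypersurface cut out by a quartic form $F\in\Z[x_1,\dots,x_n]$. Denote its singular locus by $\sing(X)$, with the convention $\dim\emptyset=-1$, and put $\Xns=X\setminus\sing(X)$. We ask when a point of
$$\Xns(\A_\Q)=\Xns(\R)\times\prod_p\Xns(\Q_p)$$
guarantees a rational point, and how the number $N_X(P)$ of rational points of height at most $P$ grows.

For non-singular $X$ the Hasse principle is expected as soon as $n\ge5$ (see \cite[\S1]{BHB}). Birch \cite{Bi} proved an asymptotic formula for $N_X(P)$ when $n-\dim\sing(X)\ge50$. Browning and Heath-Brown \cite{BHB} showed that $N_X(P)\gg P^{n-4}$ if $\Xns(\A_\Q)\neq\emptyset$ and $n-\dim\sing(X)\ge42$. The number $42$ was lowered to $41$ by Hanselmann \cite{Ha}, to $31$ by Marmon and Vishe \cite{MV}, and recently to $30$ by Diao and Wurzinger \cite{DW}. For non-singular forms the last result requires $29$ variables. We reduce this to $23$.

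\begin{thm}\label{t1}
Let $X\subset\PP^{n-1}_\Q$ be a quartic hypersurface with
\begin{equation}\label{hyp}
n-\dim\sing(X)\ge24 .
\end{equation}
Then $N_X(P)=(c_X+o(1))P^{n-4}$, where $c_X$ is the usual product of local densities. If $\Xns(\A_\Q)$ is non-empty, then $c_X>0$ and $\Xns(\Q)$ is dense in $\Xns(\A_\Q)$ for the product topology.
\end{thm}

We deduce this from a weighted count. Let $f\in\Z[x_1,\dots,x_n]$ have degree $4$ and quartic part $F$, and let $w\in C_c^\infty(\R^n)$. With $c_q$ denoting Ramanujan's sum, put
$$A(q)=q^{-n}\sum_{x\bmod q}c_q(f(x)),\qquad I(\gamma)=\int_{\R^n}w(x)e(\gamma F(x))\,dx .$$

\begin{thm}\label{t2}
Assume \eqref{hyp}. Then $\mathfrak S=\sum_qA(q)$ and $\mathfrak I=\int_\R I(\gamma)\,d\gamma$ converge absolutely, and
$$N_w(f;P):=\sum_{x\in\Z^n,\ f(x)=0}w(x/P)=\mathfrak S\mathfrak IP^{n-4}+O_{f,w}(P^{n-4-1/1000}).$$
\end{thm}

The conjectured range $n\ge5$ remains far away. We explain in \S\ref{s:over} why our estimates do not reach $22$ variables.

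\subsection*{Notation}
We write $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$. For a vector $x$, $|x|$ is the sup norm and $\|x\|$ is the distance to $\Z^n$. The Hessian matrix of $G$ is $\mathbf H_G$. A small $\ve>0$ is fixed, and $P$ is large. The notation $A\lesssim B$ means $A\ll P^{K\ve}B$ for an absolute constant $K$, and $A\approx B$ means $A\lesssim B\lesssim A$. A quantity is \emph{negligible} if it is $O_K(P^{-K})$ for every $K$. Implied constants may depend on $\ve$ and on the data in Theorem \ref{t2}.

\section{Overview of the proof}\label{s:over}

The basic sums are
$$S(\al)=\sum_{x\in\Z^n}w(x/P)e(\al f(x)),\qquad T(q,z)=\sideset{}{^*}\sum_{a\bmod q}S(a/q+z).$$
Suppose that $q\approx P^2$ has a factor $\ell\approx P^{2/3}$. Differencing along multiples of $\ell$, followed by Poisson summation, typically gives $S(a/q)\lesssim P^{5n/6}$. This is the $q$-analogue of van der Corput's method, which Heath-Brown \cite{HB94} introduced for forms in many variables. Diao and Wurzinger \cite{DW} brought it to bear on the Hasse principle, by bounding the measure of those $\al$ that have no approximation with a factorable denominator.

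For $n\le24$ even the bound $P^{5n/6}$ is too weak. We therefore also extract cancellation from the sum over $a$, as Marmon and Vishe \cite{MV} did for ordinary differencing. This calls for an exact decomposition of $N_w(f;P)$. In \S\ref{s:act} we choose the weight in the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI} so that only moduli $q\approx D$ and $q\ll P^4/D$ occur, where
\begin{equation}\label{D}
D=P^{2+\Delta/2},\qquad\Delta=0.488 .
\end{equation}
The count then splits as $\Sigma_1+\Sigma_2+\Sigma_3$.

The sum $\Sigma_3$ contains the small moduli and yields the main term. It is estimated in \S\ref{s:poi} by Poisson summation. The sum $\Sigma_1$ contains the moduli $q\approx D$ having a prime factor near $D^{1/3}$, reweighted to have mean one. For these we combine $q$-differencing with a Kloosterman refinement. The reweighting, which is in the spirit of Jutila's circle method \cite{Ju}, leaves an error $\Sigma_2=\int_0^1S(\al)E(\al)\,d\al$ in which $E$ is usually small. To bound it we prove a mean square estimate for $S$ (\S\ref{s:vdc}), and estimates up to the sixth moment for the number of factorable approximations to $\al$ (\S\ref{s:app}). The latter rest on Young's large sieve for rationals \cite{Yo}.

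In terms of $\vartheta=\log D/\log P$, our treatment of $\Sigma_1$ needs $\vartheta<3(n-8)/(n-3)$, while that of $\Sigma_3$ needs $\vartheta>4-2(n-1)/(n+2)$. These conditions are incompatible for $n=22$. For $n=23$ they read $2.24<\vartheta<2.25$, and $\Sigma_2$ adds the condition $\vartheta<119/53$. The choice \eqref{D} meets all three.

We end with a reduction. By \eqref{hyp} and Bertini's theorem, after a unimodular change of variables the form $F(x_1,\dots,x_{23},0,\dots,0)$ is non-singular. Upper bounds for $T(q,z)$, $\Sigma_1$ and $\Sigma_2$ may be proved for fixed $x_{24},\dots,x_n\ll P$ and then summed trivially over these variables. In \S\S\ref{s:pre}--\ref{s:poi} and \S\ref{s:min} we therefore assume that
\begin{quote}
$n=23$, the quartic part $F$ of $f$ is a fixed non-singular form, the coefficients of $P^{-4}f(Px)$ are $O(1)$, and the support and each derivative of $w$ are $O(1)$.
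\end{quote}
All estimates there are uniform in such $f$ and $w$. We let $p_0$ be a large constant depending on $F$.

\section{Preliminary results}\label{s:pre}

By a \emph{$j$-set} modulo $p$ we mean a closed subset of $\A^n_{\F_p}$ of degree $O(1)$ and codimension at least $j$. We first collect the results over finite fields that we quote.

\begin{lem}\label{quote}
The following hold, with constants depending only on the number of variables and on the number and degrees of the polynomials involved.
\begin{enumerate}
\item[(i)] If $2\le\deg g<p$, and the gradient of the leading form of $g$ vanishes on an affine variety of dimension $s$, then $\sum_{x\in\F_p^n}e_p(g(x))\ll p^{(n+s)/2}$.
\item[(ii)] A projective complete intersection of dimension $k$ over a finite field $\F$, with singular locus of dimension $\sigma$, has $\#\PP^k(\F)+O(|\F|^{(k+\sigma+1)/2})$ points.
\item[(iii)] Let $Y\subset\A^n_{\F_p}$ be closed, $v\in\F_p^n$ and $\kappa\in\Z$. Suppose that for each finite extension $\F$ of $\F_p$ there is $N_\F\in\R$ with
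$$\sum_{t\in\F}\big|\#\{x\in Y(\F):v\cdot x=t\}-N_\F\big|^2\ll|\F|^\kappa .$$
Then $\sum_{x\in Y(\F_p)}e_p(v\cdot x)\ll p^{\kappa/2}$.
\item[(iv)] Let $Y\subset\A^n_{\F_p}$ be closed of dimension $m$, let $g$ be a polynomial and let $1\le j\le n$. Then $\sum_{x\in Y(\F_p)}e_p(g(x)+v\cdot x)\ll p^{(m+j-1)/2}$ for all $v$ outside a $j$-set.
\end{enumerate}
\end{lem}

Part (i) is \cite[Lemma 7]{BHB}, and (ii) is due to Hooley and Katz \cite{Ho91}. Part (iii) is Hooley's method of moments, as stated in \cite[Theorem A.1]{BB}. Part (iv) is the stratification theorem of Fouvry and Katz \cite[Theorem 1.1]{FK}, in the uniform version proved for unipotent groups in \cite[Chapter 2]{FFK}; see also \cite{BKW}.

\begin{lem}\label{count}
Let $b\le P^2$ be cube-free, and for each $p\mid b$ let $A_p$ be a $j_p$-set. If $0\le\kappa\le1/2$, then any cube of side $B\ge b^\kappa$ contains
$\lesssim B^n\prod_{p^e\|b}p^{-e\kappa j_p}$
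integer points that reduce into every $A_p$.
\end{lem}

\begin{proof}
By \cite[Lemma 4]{BHB} the number is $\lesssim\max_{0\le t\le n}B^{n-t}\prod_{j_p>t}p^{t-j_p}$. Now use $B\ge b^\kappa$ and $p\ge p^{e\kappa}$.
\end{proof}

For the rest of the section we work over an algebraically closed field $k$ of characteristic $0$ or $p>p_0$. Singular loci are defined by the Jacobian criterion. The next lemma is a familiar case of Zak's theorem on tangencies.

\begin{lem}\label{zak}
Let $V$ be a projective complete intersection of forms $G_i$ of degrees at least $2$, and let $v\ne0$. Let $\Gamma$ be an irreducible variety of non-singular points of $V$, at each of which $v$ lies in the span of the $\nabla G_i$. Then $\dim(\overline\Gamma\cap\sing V)\ge\dim\Gamma-1$.
\end{lem}

\begin{proof}
Otherwise $\overline\Gamma$ contains a complete curve that avoids $\sing V$. On this curve $v=\sum A_i\nabla G_i$, where $A_i$ is a regular section of $\mathcal O(1-\deg G_i)$. All such sections vanish, a contradiction.
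\end{proof}

For $h\in k^n\setminus\{0\}$ put $g_h(x)=f(x+h)-f(x)$. Its cubic part $h\cdot\nabla F$ is non-zero. For $r\in\{1,2\}$ let $(f_1,\dots,f_r)$ be $(g_h)$ or $(f,g_h)$ respectively, and put $m=n-r$. Let $Y\subset\A^n$, $\overline Y\subset\PP^n$ and $Y_\infty\subset\PP^{n-1}$ be defined by the $f_i$, by their homogenisations and by their leading forms. Since $F$ is irreducible, these are complete intersections. Put
$$s=s_r(h)=1+\dim\sing Y_\infty,$$
so that $s\le m$ and $\dim\sing\overline Y\le s$.

For $v\neq0$ let $\Gamma_v$ be the set of non-singular points of $Y$ at which $v$ lies in the span of the $\nabla f_i$. Define $\Gamma_v^\infty\subset Y_\infty$ in the same way. Lemma \ref{zak} gives $\dim\Gamma_v^\infty\le s$. The points at infinity of $\overline{\Gamma_v}$ lie in $\Gamma^\infty_v\cup\sing Y_\infty$, and hence $\dim\Gamma_v\le s+1$. We set
$$\Omega_h=\{0\}\cup\{v\ne0:\dim\Gamma_v=s+1\}.$$
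Finally let $\tau(h)$ be the dimension of the singular locus of the affine hypersurface $g_h=0$.

\begin{lem}\label{geom}
Let $j\ge1$.
\begin{enumerate}
\item[(i)] The set of $h$ with $s_r(h)\ge j$ has codimension at least $j$.
\item[(ii)] The set of $h$ with $\tau(h)\ge j-1$ has codimension at least $j$.
\item[(iii)] Suppose that $r=2$ or $s\le10$. Then either $\Omega_h$ has codimension at least $s+2$, or $\tau(h)\ge s$.
\end{enumerate}
The closures of all these sets have degree $O(1)$.
\end{lem}

\begin{proof}
The sets are fibres of constructible families over $\Z$, parametrised by $h$ and the coefficients of $f$. This bounds their degrees. The assertions are first order statements, so we may assume that $k$ has characteristic zero. Note that $\nabla F$ and $\nabla f$ are finite maps.

(i) For $r=1$ this is \cite[Lemma 1]{BHB}. Let $r=2$ (compare \cite[Lemma 2]{HB94}). If $x$ is singular on $Y_\infty$ then $\mathbf H_F(x)h\in k\nabla F(x)$. Since $\mathbf H_F(x)x=3\nabla F(x)$, this means that $h\in\ker\mathbf H_F(x)+kx$. Let $\Lambda$ be an irreducible subvariety of $\{F=0\}\setminus\{0\}$ on which $\mathbf H_F$ has constant corank $t$. As $\nabla F$ is finite, the tangent space to $\Lambda$ at a general point $x$ meets $\ker\mathbf H_F(x)$ trivially. Both spaces are orthogonal to $\nabla F(x)$, whence $\dim\Lambda+t+1\le n$. Thus the pairs $(x,h)$ form a set of dimension at most $n$, and (i) follows.

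(ii) It suffices to show that
$$\{(x,h):h\ne0,\ g_h(x)=0,\ \nabla g_h(x)=0\}$$
has dimension at most $n-1$. Suppose that it has a component $I$ of dimension at least $n$. The map $\xi=\nabla f(x)=\nabla f(x+h)$ has finite fibres on $I$, so it is dominant. Differentiating $g_h(x)=0$ along $I$ gives $\xi\cdot dh=0$. Hence $(x,h)\mapsto(h,\xi)$ maps an open part of $I$ into the conormal bundle of the image of $I$ under $h$. That bundle is irreducible of dimension $n$, so this map is dominant too.

It follows that, for general $(h,\xi)$ in the image, $(h,t\xi)$ is in the image for infinitely many $t$. The set $\{x:\nabla f(x)\in k\xi,\ \nabla g_h(x)=0\}$ therefore has a point $y$ at infinity. There $0\neq\nabla F(y)\in k\xi$ and $\mathbf H_F(y)h=0$. So the general vector $\xi$ is a critical value of $\nabla F$, which is impossible.

(iii) Suppose that $\dim\Omega_h\ge n-s-1$, and note that $n-s-1\ge1$. The map $(x,a)\mapsto\sum a_i\nabla f_i(x)$ is defined on the $n$-dimensional variety $Y_{\rm ns}\times\A^r$, and its fibre over $v\neq0$ is $\Gamma_v$. On some component $Y'\times\A^r$ its general fibre must therefore have dimension $s+1$. The function $v\cdot x$ is locally constant on $\Gamma_v$, so a general tangent hyperplane of $\overline{Y'}$ has a contact locus of dimension $s+1$. By the biduality theorem \cite{Kl} this locus is a linear space $\Pi$. Such spaces cover a dense subset of $Y'$.

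If $r=2$ then $F$ vanishes on a vector space of dimension $s+1$, whence $s+1\le n/2$. So $s\le10$ in both cases. Thus $\overline Y$ is non-singular in codimension one, and so is reduced and irreducible. By Lemma \ref{zak}, a general $\Pi$ contains one of the finitely many $s$-dimensional components of $\sing\overline Y$. Hence some fixed component $S$ lies in the general $\Pi$. Moreover $S$ does not lie at infinity, because $\dim\sing Y_\infty<s$.

For each affine point $x_0\in S$ the variety $Y$ is now a cone with vertex $x_0$. The only polynomials of degree at most $3$ that vanish on $Y$ are the scalar multiples of $g_h$. Hence $g_h$ is a cubic form in $x-x_0$, and is singular at $x_0$. This gives $\tau(h)\ge s$.
\end{proof}

\section{Exponential sums: the main estimate}\label{s:exp}

Let $\ell$ be a prime. For $h\in\Z^n$ the polynomial $g=\ell^{-1}g_{\ell h}$ has integer coefficients and cubic part $h\cdot\nabla F$. For $r=0,1,2$ respectively, define $\psi_q(x)$ to be
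$$e_q(ag(x)),\qquad c_q(g(x)),\qquad c_q(f(x))\,c_q(f(x+\ell h)).$$
Here $\gcd(a,q)=1$ if $r=0$, and $\ell\nmid q$ if $r\ge1$. Put
$$\lambda_q(h,v)=q^{-(n+r)/2}\sum_{x\bmod q}\psi_q(x)e_q(v\cdot x).$$
Let $\theta_0=\theta_2=1/2$ and $\theta_1=12/23$, and suppose that
\begin{equation}\label{kappa}
\kappa_1+\kappa_2=\theta_r,\qquad 1/n\le\kappa_1\le\kappa_2 .
\end{equation}
We say that a set of pairs $(h,v)$ has \emph{type} $(i,j)$ if it is described by $h\in A$ and $v\in B_h$ modulo $p$, where $A$ is an $i$-set and each $B_h$ is a $j$-set.

\begin{lem}\label{local}
Let $p>p_0$. Let $q=p$, or let $q=p^2$ and $r=0$. Then $|\lambda_q|$ is bounded by a constant times a sum of $O(1)$ functions $q^{\kappa_1i+\kappa_2j}1_{\mathcal S}$, where $\mathcal S$ has type $(i,j)$.
\end{lem}

\begin{proof}
Fix a large constant $C$. The \emph{level} of $(h,v)$ is the least integer $j\ge0$ with $|\lambda_q(h,v)|\le Cq^{j/2}$.

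Let $r=0$, and put $s_1(0)=n$. If $q=p$, parts (i) and (iv) of Lemma \ref{quote} show that a pair of level $j$ has $s_1(h)\ge j$ and has $v$ in a $j$-set. If $q=p^2$ then
$$|\lambda_q(h,v)|\le\#\{x\bmod p:a\nabla g(x)+v\equiv0\}.$$
The fibres of $\nabla g$ have dimension at most $s_1(h)$, and those of dimension at least $j$ lie above a $j$-set. So the same conclusion holds. By Lemma \ref{geom}(i) the pairs of level $j$ lie in a set of type $(j,j)$, which suffices.

Let $r\ge1$ and $p\mid h$. If $r=1$ then $|\lambda_p|\le p^{(n+1)/2}1_{p\mid v}$, and we use a set of type $(n,n)$. If $r=2$ then $\psi_p=(p-2)c_p(f)+p-1$, so that $\lambda_p\ll p+p^{n/2}1_{p\mid v}$ by Lemma \ref{quote}(i). Here we use sets of types $(n,0)$ and $(n,n)$.

Finally let $r\ge1$ and $p\nmid h$. We use the notation of \S\ref{s:pre} for the vector $\ell h$. We have $\psi_p=p1_Y-1$ if $r=1$, and
$$\psi_p=p^21_Y-1-c_p(f(x))-c_p(f(x+\ell h))$$
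if $r=2$. By Lemma \ref{quote}(i),
$$\lambda_p(h,v)=p^{-m/2}\Big(\sum_{x\in Y(\F_p)}e_p(v\cdot x)-p^m1_{p\mid v}\Big)+O(1).$$
By Lemma \ref{quote}(iv), a pair of level $j$ has $v$ in a $j$-set. We claim that the level is at most $s+1$, and at most $s$ if $v\notin\Omega_{\ell h}$. For $p\mid v$ this follows from Lemma \ref{quote}(ii), applied to $\overline Y$ and $Y_\infty$.

For $p\nmid v$ put $Y_t=\overline Y\cap\{v\cdot x=tx_0\}$ and $d=\max\{s,\dim\Gamma_v\}$. Consider the pairs $(x,t)$ with $x\in\sing Y_t$. If $x$ is affine, then it lies in $\sing Y\cup\Gamma_v$ and determines $t$. If $x$ is a non-singular point of $Y_\infty$, then it lies in $\Gamma^\infty_v$ and again determines $t$. The remaining $x$ lie in $\sing Y_\infty$, which has dimension $s-1$. So these pairs form a variety of dimension at most $d$. It follows that $\dim\sing Y_t\le d$ for all $t$, with equality for only $O(1)$ values of $t$. Now
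$$\#Y_t(\F)=\#\PP^{m-1}(\F)+O(|\F|^{(m+\dim\sing Y_t)/2})$$
by Lemma \ref{quote}(ii), this being trivial if $\dim Y_t=m$. The part of $Y_t$ at infinity does not depend on $t$. Hence Lemma \ref{quote}(iii) applies with $\kappa=m+d$, and the claim follows.

Thus a pair of level $j\geq1$ has either $s\ge j$, or $s=j-1$ and $v\in\Omega_{\ell h}$. By Lemma \ref{geom} such pairs are covered by sets of types $(j,j)$ and $(j-1,j+1)$, together with a set of type $(j-1,j)$ when $r=1$ and $j\ge12$. The first two types are acceptable by \eqref{kappa}. So is the third, because
$$(j-1)\kappa_1+j\kappa_2\ge\tfrac{12}{23}(j-\tfrac12)\ge j/2\qquad(j\ge12).\qedhere$$
\end{proof}

\begin{pro}\label{main}
Let $q=bc$ with $\gcd(b,c)=1$, where $b$ has no prime factor $p\le p_0$. Assume that $b$ is cube-free if $r=0$, and square-free otherwise. Put $V=q/P$, and suppose that
$$c\le V\le b^{1/2},\qquad P^{1/5}\lesssim H\lesssim V/\sqrt c,\qquad HV/\sqrt c\gtrsim b^{\theta_r}.$$
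Let the weights $w_h$ have support $O(1)$ and $j$th derivatives $O_j(P^{O(j\ve)})$. Then
$$\sum_{|h|\le H}\Big|\sum_{x\in\Z^n}w_h(x/P)\psi_q(x)\Big|\lesssim H^nq^{n/2}b^{r/2}c^r .$$
\end{pro}

\begin{proof}
Note that $P\le b\le P^2$. Take $\kappa_1=\min\{\theta_r/2,\log H/\log b\}$ and $\kappa_2=\theta_r-\kappa_1$. Then \eqref{kappa} holds, $H\ge b^{\kappa_1}$ and $V/\sqrt c\gtrsim b^{\kappa_2}$.

By Poisson summation and the Chinese remainder theorem, the sum over $x$ is, up to a negligible error,
$$\ll P^nb^{(r-n)/2}\sum_{|v|\lesssim V}\mu_h(v)\prod_{p^e\|b}|\lambda_{p^e}(h,u_pv)| .$$
Here the $u_p$ are units, and when $r=0$ the number $a$ is also multiplied by a unit in each factor. The function $\mu_h\geq0$ has period $c$, and $\sum_{v\bmod c}\mu_h(v)^2\le c^{2r}$ by Parseval's identity.

Insert Lemma \ref{local} and expand the product into $\lesssim1$ terms. Consider a term with types $(i_p,j_p)$. By Lemma \ref{count} it involves $\lesssim H^n\prod p^{-e\kappa_1i_p}$ vectors $h$. Fix one of them, and let $\mathcal V$ be the set of $v$ that occur with it. Write $V=b^{\kappa'}$ and $V/c=b^{\kappa''}$. By Lemma \ref{count} we have $\#\mathcal V\lesssim V^n\prod p^{-e\kappa'j_p}$, and each class modulo $c$ contains $\lesssim(V/c)^n\prod p^{-e\kappa''j_p}$ elements of $\mathcal V$. Since $\kappa'+\kappa''\ge2\kappa_2-O(\ve)$, Cauchy's inequality gives
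$$\sum_{v\in\mathcal V}\mu_h(v)\lesssim V^nc^{r-n/2}\prod p^{-e\kappa_2j_p}.$$
The two products cancel the coefficient from Lemma \ref{local}, and the result follows.
\end{proof}

\section{Estimating $S(\al)$: van der Corput differencing}\label{s:vdc}

We draw one consequence of Proposition \ref{main} for each value of $r$. The first is a variant of \cite[Proposition 2.1]{DW}. The second is an $\ell$-adic form of the averaged differencing in \cite{HB07,Ha}, combined with a Kloosterman refinement.

\begin{pro}\label{vdc}
Let $\ell$ be a prime.
\begin{enumerate}
\item[(i)] Let $1/5\le\eta\le1/3$ and $\rho\ge0$. Suppose that $\ell\approx P^{1-\eta-\rho}$, that $q\approx P^{2-2\eta}$ has cube-full part $\lesssim1$, that $\gcd(a,q)=1$ and that $|z|\lesssim P^{\rho-4}$. Then
$$S(a/(\ell q)+z)\lesssim P^{n-n\eta/2}.$$
\item[(ii)] Let $1/4\le\eta\le6/17$. Suppose that $\ell\approx P^{1-\eta}$, that $q\approx\ell^{23/11}$, that $\ell q$ has square-full part $\lesssim1$ and that $|z|\lesssim P^{-4}$. Then
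$$\sideset{}{^*}\sum_{a\bmod\ell q}|S(a/(\ell q)+z)|^2\lesssim qP^{2n-n\eta}.$$
\item[(iii)] Suppose that $\ell\approx D^{1/3}$, that $q\approx D^{2/3}$, that $\ell q$ has square-full part $c_0\le P^\Delta$ and that $|z|\le P^{-4}$. Then
$$T(\ell q,z)\lesssim(c_0D)^{1/2}P^{n/2}D^{n/6}.$$
\end{enumerate}
\end{pro}

\begin{proof}
We apply Proposition \ref{main} with
$$w_h(x)=w(x+\ell h/P)\overline{w(x)}\,e(zg_{\ell h}(Px)).$$
This is permissible, since $|z|\ell HP^3\lesssim1$ in each case below. We take $c$ to be the cube-full part of $q$ in (i) and the square-full part otherwise, enlarged by a bounded factor so as to contain the primes $p\le p_0$ that divide $q$.

(i) Take $H=P^\eta$. Then $H\lesssim V$ and $HV\approx q^{1/2}$. Van der Corput's inequality with the shifts $\ell h$, and the case $r=0$, give
$$|S|^2\lesssim P^nH^{-n}\sum_{|h|\le H}\Big|\sum_xw_h(x/P)e_q(ag(x))\Big|\lesssim P^nq^{n/2}.$$

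(ii) Write $a/(\ell q)\equiv a_1/\ell+a_2/q \pmod 1$, and let $S_u$ be the part of $S(a_2/q+z)$ with $x\equiv u\bmod\ell$. Each congruence $f(u)\equiv t\bmod\ell$ has $O(\ell^{n-1})$ solutions. Therefore
$$\sum_{a_1\bmod\ell}|S|^2=\ell\sum_{t\bmod\ell}\Big|\sum_{f(u)\equiv t}S_u\Big|^2\ll\ell^n\sum_{u\bmod\ell}|S_u|^2 .$$
Expand the squares and sum over $a_2$. This produces the sum of Proposition \ref{main} with $r=1$ and $H\asymp P/\ell$. We have $HV\approx q/\ell\approx q^{12/23}$, and $H\lesssim V$ because $\eta\le6/17$. The total is thus $\lesssim\ell^nH^nq^{12}\approx qP^n\ell^n$.

(iii) Split $x$ into classes $u$ modulo $\ell$ and apply Cauchy's inequality, using $\sum_uc_\ell(f(u))^2\ll\ell^{n+1}$. With $H\asymp P/\ell$ this gives
$$|T(\ell q,z)|^2\ll\ell^{n+1}\sum_{|h|\le H}\Big|\sum_xw_h(x/P)c_q(f(x))c_q(f(x+\ell h))\Big|.$$
Here $H\approx P^{0.252}$, $V\approx P^{0.496}$ and $c\ll P^{0.488}$. Hence $c\le V\le b^{1/2}$, $H\lesssim V/\sqrt c$ and $HV/\sqrt c\approx b^{1/2}$. The case $r=2$ yields $|T|^2\lesssim P^n\ell qc\,q^{n/2}$.
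\end{proof}

\section{Estimating $T(q,z)$: Poisson summation}\label{s:poi}

Birch's form of Weyl's inequality is too weak in $23$ variables, even close to the major arcs. The following estimate replaces it.

\begin{pro}\label{direct}
Let $R\ge1$ and $Z=1+P^4|z|$, and suppose that $RZ\le P^{9/5}$. Then
$$Z\sum_{R\le q<2R}|T(q,z)|\lesssim P^n\big((RZ)^{25/2}P^{-22}+(RZ)^{-1/36}\big).$$
\end{pro}

\begin{proof}
Write $q=bm^2d$, where $m^2d$ is the cube-full part of $q$ and $d$ is square-free. Then $d\mid m$. Let $b_1$ be the product of the primes $p\|q$, and put
$$B=bd,\quad C=qZ,\quad\Theta=\frac{\sqrt C}P,\quad L=\frac P{m\sqrt Z},\quad V=\frac BL=\Theta\sqrt B .$$
We shall prove that
\begin{equation}\label{Tq}
T(q,z)\lesssim P^nqb_1^{-1/2}\big(\Theta^{n-1}+B^{-1/4}C^{-n/18}\big).
\end{equation}
Comparison with Euler products shows that
$$\sum_{q<2R}(qb_1)^{-1/2}\lesssim1,\qquad\sum_{q<2R}(qB)^{-1/4}b_1^{-1/2}\lesssim1 .$$
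Since $5/4-23/18=-1/36$, the proposition then follows from \eqref{Tq}.

Open $c_{m^2d}$ as a sum over $a$, and fix $a$. Replace $x$ by $u+my$ and average over $|y|\le L$ with a smooth weight; note that $L\gg P^{1/10}$. For each $u\ll P$ the sum over $y$ takes the form
$$\sum_yw_u(y/L)\,c_b(f(u+my))\,e_d(aQ_u(y))\,e(\beta\,y\cdot\nabla f(u)/B),\qquad\beta=\frac{ab}m+Bmz .$$
Here $Q_u$ is the quadratic part of $f(u+y)$. The weight $w_u$ has bounded derivatives, because $|z|P^2(mL)^2\le1$.

Apply Poisson summation modulo $B$. Only the frequencies $v$ with $|v-\beta\nabla f(u)|\le P^\ve V$ matter, and the complete sums are bounded as follows. Modulo $p\|b$ we get $O(p^{(n+1)/2})$ for $v$ outside a $1$-set, and $O(p^{(n+2)/2})$ always, by Lemma \ref{quote}. Modulo $p^2\|b$ we get $O(p^{n+2})$, since $\nabla f$ has finite fibres for $p>p_0$. Modulo $d$ we have a Gauss sum, of size at most $(d^nM(u))^{1/2}$, where
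$$M(u)=\#\{y\bmod d:\mathbf H_f(u)y\equiv0\}.$$
The mean of $M(u)$ over $u\bmod d$ is $\lesssim1$, by \cite[Lemma 3]{BHB}. Let $\varrho(v)$ be the product of the $p\mid b_1$ for which $v$ lies in the exceptional $1$-set. Up to a negligible error, we obtain
\begin{equation}\label{Tq2}
T(q,z)\lesssim qb_1^{-1/2}B^{-n/2}\max_a\sum_{u\ll P}M(u)^{1/2}\sum_{|v-\beta\nabla f(u)|\le P^\ve V}\varrho(v)^{1/2}.
\end{equation}

Suppose that $V\ge1$. Lemma \ref{count}, applied to each divisor of $b_1$, bounds the inner sum by $\lesssim V^n(1+b_1^{1/2}/V)\ll V^n/\Theta$. This gives \eqref{Tq}.

Suppose now that $V<1$, and put $K=\min\{V^{-1},(m\sqrt Z/d^3)^{1/9}\}$. We claim that, in each class modulo $d$, the proportion of $u\ll P$ with $\|\beta\nabla f(u)\|\le P^\ve V$ is $\lesssim K^{-n}$. Granting this, \eqref{Tq2} yields
$$T(q,z)\lesssim P^nq(K\sqrt B)^{-n}\le P^nq\big(\Theta^n+B^{-n/9}C^{-n/18}\big).$$
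This implies \eqref{Tq}, since now $\Theta<B^{-1/2}$.

The claim is trivial if $K\lesssim1$. Otherwise choose a positive integer $t\approx(VK)^{-1}$ coprime to $m$. Then $t\beta=a'/m+z'$, with $\gcd(a',m)=1$ and $P^3|z'|\approx(Z-1)/(K\sqrt Z)$. The vectors $u$ in question satisfy $\|t\beta\nabla f(u)\|\lesssim K^{-1}$. By Fej\'er's kernel their proportion is $\lesssim K^{-n}\sum_{|k|\le K}|E_k|$, where $E_k$ is the mean of $e(t\beta\,k\cdot\nabla f(u))$ over the class.

Each $E_k$ is a cubic Weyl sum of length $P/d$. Put $\mathbf M=d^3\mathbf H_{k\cdot\nabla F}(y)y'$. Two Weyl differencing steps and Davenport's shrinking lemma \cite[Chapters 12 and 13]{Da} give
$$|E_k|^4\lesssim U^{-2n}\#\{y,y'\ll U:\|t\beta\mathbf M\|\ll U^2d^3P^{-3}\}$$
for $1\le U\le P/d$. Take $U=K^4P^{-A\ve}$ with a large absolute constant $A$, so that
$$|\mathbf M|\ll d^3KU^2\le m\sqrt ZP^{-2A\ve}.$$
For the pairs counted we have $\|a'\mathbf M/m\|\lesssim mZP^{-3}$. As $m^2Z\ll P^{9/5}$, this forces $m\mid\mathbf M$, and then $|z'\mathbf M|\ll U^2d^3P^{-3}$. If $Z\le2$ the displayed bound gives $|\mathbf M|<m$. If $Z>2$ then $|\mathbf M|\lesssim d^3KU^2/\sqrt Z$, and again $|\mathbf M|<m$. Hence $\mathbf M=0$.

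Put $s=s_1(k)$, computed over $\overline\Q$. The equation $\mathbf M=0$ defines a variety of dimension at most $n+s$ by \cite[Lemma 3]{BHB}, so that $E_k\lesssim U^{(s-n)/4}\approx K^{s-n}$. By Lemma \ref{geom}(i) there are $O(K^{n-s})$ such $k$. This proves the claim.
\end{proof}

\section{Approximations with factorable denominators}\label{s:app}

Let $P^3\le M\le P^4$. Each real $\al$ defines a norm
$$\|(q,a)\|_\al=\max\{|q|,M|q\al-a|\}$$
on $\R^2$, whose unit ball has area $4/M$. Let $\mu_M(\al)\le\sqrt M$ be the least norm of a non-zero integer vector. Non-zero integer vectors with $q=0$ have norm at least $M$, and
\begin{equation}\label{det}
2\|e\|_\al\|e'\|_\al\ge M|\det(e,e')| .
\end{equation}
We shall also use the fact that a symmetric convex set of area $A$ contains
\begin{equation}\label{prim}
O(1+A/m)
\end{equation}
primitive vectors $(q,a)$ with $m\mid q$.

Fix $Q\le P^{5/2}$ and $N$ with $M/(4Q)\le N\le\sqrt M$. Put
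$$\cA=\cA_M(N)=\{\al\in[0,1):N<\mu_M(\al)\le2N\},$$
and $U_1=Q/N$, $U_2=QN/M$, $J=U_1U_2=Q^2/M$. A \emph{frame} for $\al\in\cA$ is a basis $e_i=(q_i,a_i)$ of $\Z^2$ with $\|e_1\|_\al\le2N$ and $\|e_2\|_\al\le3M/N$. Let $\mathcal F$ be the set of pairs $\mathbf q=(q_1,q_2)$ that come from frames. These are coprime, with $0<|q_1q_2|\le6M$.

Let $\mathcal U$ be the set of primitive $u\in\Z^2$ with $|u_i|\le6U_i$, so that $\#\mathcal U\ll J$. By \eqref{det}, in any frame, every primitive vector of norm at most $Q$ equals $u_1e_1+u_2e_2$ with $u\in\mathcal U$. Also $0<|u\cdot\mathbf q|\ll Q$ for $u\in\mathcal U$ and $\mathbf q\in\mathcal F$.

\begin{lem}\label{transfer}
Suppose that $0\le G(\al)\le\Xi(\mathbf q)$ for every $\al\in\cA$ and every frame for $\al$. Then $\int_\cA G\ll N^2M^{-2}\sum_{\mathbf q\in\mathcal F}\Xi(\mathbf q)$.
\end{lem}

\begin{proof}
Take a basis $e_1,e_2$ that attains the successive minima. Then $e_1,e_2+je_1$ is a frame for $0\le j\le M/N^2$. So each $\al$ has $\gg M/N^2$ frames.

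Conversely, $\mathbf q$ and the sign of the determinant fix $(a_1,a_2)$ up to an integer translation of $\al$. For a frame we have $1\le3|q_1|/N+2N|q_2|/M$, so that $|q_1|\gg N$ or $|q_2|\gg M/N$. In either case $\al$ is confined to an interval of length $O(1/M)$.
\end{proof}

Let $L\ge P^{1/2}$. Write $\omega(q)$ for the number of primes $\ell\in(L,2L]$ that divide $q$, and put $\sigma=\sum_{L<\ell\le2L}(\ell-1)^{-1}\asymp1/\log L$. We need the dual form of Young's inequality \cite[Theorem 1.3]{Yo}, which states that
\begin{equation}\label{young}
\sum_{\substack{0<|q_1q_2|\le Y\\\gcd(q_1,q_2)=1}}\Big|\sum_{d\le R}\ \sideset{}{^*}\sum_{\chi\bmod d}b_\chi\chi(q_1)\overline\chi(q_2)\Big|^2\ll(R^2+Y)^{1+\ve}\sum_\chi|b_\chi|^2,
\end{equation}
the characters being primitive.

\begin{lem}\label{sieve}
Let $k\in\{1,2,3\}$, and suppose that $L^{2k}\le M$ and $J\le LP^{-\ve}$. For a fixed smooth $\Phi$ supported in $[-1,1]^2$, put
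$$\mathcal D(\al)=\sum_{\gcd(q,a)=1}\Phi\Big(\frac qQ,\frac{M(q\al-a)}Q\Big)(\omega(q)-\sigma).$$
Then $\int_\cA|\mathcal D|^{2k}\lesssim N^2M^{-1}J^k$.
\end{lem}

\begin{proof}
In any frame, the weight is a function of $(u_1/U_1,u_2/U_2)$ whose support and derivatives are bounded uniformly in $\al$. We expand it in a Fourier series, with uniformly decaying coefficients. By H\"older's inequality and Lemma \ref{transfer}, it is then enough to prove that $\sum_{\mathcal F}|\Xi|^{2k}\lesssim MJ^k$, where
$$\Xi(\mathbf q)=\sum_{u\in\mathcal U}\beta(u)(\omega(u\cdot\mathbf q)-\sigma)$$
and the $\beta(u)\in[-1,1]$ do not depend on $\mathbf q$. The terms with $u_1u_2=0$ contribute $O(1)$, and we discard them. In the others $0<|u_i|<L$. Put
$$\xi_\ell=\frac1{\ell-1}\sum_{\substack{\chi\bmod\ell\\\chi\ne\chi_0}}B(\chi)\chi(q_1)\overline\chi(q_2),\qquad B(\chi)=\sum_u\beta(u)\chi(-u_1)\overline\chi(u_2).$$
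Then $\xi_\ell=\sum_u\beta(u)(1_{\ell\mid u\cdot\mathbf q}-(\ell-1)^{-1})$, except for the $O(1)$ primes $\ell\mid q_1q_2$.

Since $J\le LP^{-\ve}$, two elements of $\mathcal U$ that are proportional modulo $\ell$ agree up to sign. It follows that
$$\xi_\ell\ll1,\qquad\Xi=\sum_\ell\xi_\ell+O(1),\qquad\sum_{\chi\bmod\ell}|B(\chi)|^2\ll\ell J .$$
Moreover $\sum_\ell|\xi_\ell|\ll J$, because $\omega(u\cdot\mathbf q)\ll1$. Let $E_k$ be the $k$th elementary symmetric function of the $\xi_\ell$. Newton's identities now give $|\Xi|^k\ll|E_k|+J^{k/2}$. But $E_k$ is a sum of the shape in \eqref{young}, with $R=(2L)^k$ and $\sum|b_\chi|^2\ll J^k$. The lemma follows.
\end{proof}

\begin{lem}\label{full}
Let $k\in\{2,3\}$, $Y\ge1$ and $\theta=Y^{1/k-1}$. Let $\mathcal R_k(\al;Y)$ be the number of primitive $(q,a)$ of norm at most $Q$ such that $q$ has a $k$-full divisor exceeding $Y$. Then
$$\int_\cA\mathcal R_k(\al;Y)^2\,d\al\lesssim N^2M^{-1}(J\theta+J^2\theta^2).$$
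\end{lem}

\begin{proof}
The set $\mathcal M$ of non-zero integers $y\ll Q$ with such a divisor has $O(Q\theta)$ elements. By Lemma \ref{transfer} we must count the $(\mathbf q,u,u')\in\mathcal F\times\mathcal U^2$ for which $y=u\cdot\mathbf q$ and $y'=u'\cdot\mathbf q$ lie in $\mathcal M$.

Let $u'=\pm u$. Given $y$ and $u$, there are $O(1+N/|u_2|)$ choices of $\mathbf q$ if $u_2\ne0$, and $O(M/N)$ if $u=(\pm1,0)$. The total is $\lesssim Q\#\mathcal M\ll MJ\theta$.

Let $u'\ne\pm u$. Fix $y,y',u_2,u_2'$, and put $g=\gcd(u_2,u_2')$ and $t=\max\{|u_2|,|u_2'|\}$. The non-zero integer $u_2'y-u_2y'$ is divisible by $q_1$, which leaves $\lesssim1$ choices for $q_1$. Then $gq_2$ is determined modulo $q_1$, and $q_2$ lies in an interval of length $O(U_1|q_1|/t)$. As $t\ll U_2\le U_1$, there are $O(gU_1/t)$ choices for $q_2$. These determine $u_1$ and $u_1'$. Since $\sum_{u_2,u_2'}g/t\lesssim U_2$, the total is $\lesssim J(\#\mathcal M)^2\ll MJ^2\theta^2$.
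\end{proof}

\begin{pro}\label{approx}
Let $k\in\{2,3\}$, and suppose that $L^{2k}\le M$, $J\le LP^{-\ve}$ and $N\ge P^{\ve/2}M/Q$. Then every $\al\in\cA$ outside a set of measure $\lesssim N^2M^{-1}J^{-k}$ has $\gtrsim J$ reduced approximations $a/q$ such that
$$Q/2\le q\le Q,\qquad|\al-a/q|\le2/M,\qquad\omega(q)\ge1,$$
and such that the $k$-full part of $q$ is at most $P^\ve$.
\end{pro}

\begin{proof}
Take a non-zero $\Phi\ge0$ supported in $[1/2,1]\times[-1,1]$. Since $U_1\ge U_2\ge P^{\ve/2}$, M\"obius inversion in the coordinates $u$ shows that the sum of the weights in $\mathcal D(\al)$ is $\gg J$. By Lemma \ref{sieve}, outside an acceptable set there are $\gg J/\log P$ fractions with the first three properties.

Put $Y=(JP^{-\ve/2})^k$. By \eqref{prim}, the number of these fractions for which $q$ has a $k$-full divisor in $(P^\ve,Y]$ is $\ll JP^{-\ve/2}+Y^{1/k}\ll JP^{-\ve/2}$. By Lemma \ref{full} we also have $\mathcal R_k(\al;Y)\le JP^{-\ve/2}$ outside a set of measure $\lesssim N^2M^{-1}(J^{-k}+J^{2-2k})$. This is acceptable, as $k\ge2$.
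\end{proof}

\section{Activation of the circle method}\label{s:act}

Fix a real $\varpi\in C_c^\infty((1/2,1))$ with
$$\int\varpi(t)\,dt=1,\qquad\int\varpi(t)\frac{dt}t=0 .$$
It is the second condition that removes the moduli between $P^4/D$ and $D$. For $x>0$ and $y\in\R$ put
$$W_1(x)=\sum_{j\ge1}\frac{\varpi(jx)}{jx},\qquad W_2(y)=-\sum_{j\ge1}\frac{\varpi(|y|/j)}j .$$
When we apply Poisson summation in $j$, the zero frequencies vanish. Hence $W_1$ and all its derivatives are $O_K(x^K)$ for every $K$, and $W_2$ is a Schwartz function. Also $W_1(x)=0$ for $x\ge1$, and $W_2(y)=0$ for $|y|\le1/2$. The identity
$$\int_0^\infty W_2(y)y^{s-1}dy=-\zeta(1-s)\int\varpi(t)t^{s-1}dt$$
holds for $\Re s<0$, and hence for all $s$. At $s=1$ it gives $\widehat W_2(0)=1$.

As in \cite{DFI}, the sum $\sum_{d\mid m}(\varpi(d/D)-\varpi(|m|/(dD)))$ vanishes for $m\ne0$. For $m=0$ it equals $D$, up to a negligible error. Insert $1_{d\mid m}=d^{-1}\sum_{q\mid d}c_q(m)$. With a negligible error we obtain
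$$1_{m=0}=\frac1{D^2}\sum_qW_1(q/D)c_q(m)+\sum_q\frac{c_q(m)}{qD}W_2\Big(\frac m{qD}\Big).$$
Fix $\phi\in C_c^\infty((-1,1))$ with $\int\phi=1$. Multiply the identity by $\int\phi(t)e(tm/P^4)\,dt$, put $m=f(x)$, and sum against $w(x/P)$. The second term becomes
$$\Sigma_3=\sum_{q\ll P^4/D}\int_\R p_q(z)T(q,z)\,dz,\qquad p_q(z)=\int\phi(t)\widehat W_2\big(qD(z-tP^{-4})\big)dt .$$
In this range of $q$ we have
\begin{equation}\label{pq}
p_q(z)\ll_K(1+qD|z|)^{-K},\qquad p_q(z)=1+O\big(qD(|z|+P^{-4})\big).
\end{equation}

To split the first term, define $\omega$ and $\sigma$ with $L=D^{1/3}$. Put $\nu(q)=\omega(q)/\sigma$ if the square-full part of $q$ is at most $P^\Delta$, and $\nu(q)=0$ otherwise. On writing $1=\nu(q)+(1-\nu(q))$, we find that
\begin{equation}\label{split}
N_w(f;P)=\Sigma_1+\Sigma_2+\Sigma_3+O(1),
\end{equation}
where
$$\Sigma_1=\frac1{D^2}\sum_qW_1(q/D)\nu(q)\int\phi(t)T(q,tP^{-4})\,dt,\qquad\Sigma_2=\int_0^1S(\al)E(\al)\,d\al,$$
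and
$$E(\al)=P^{-\Delta}\sum_{q\ge1}\ \sum_{\substack{a\in\Z\\\gcd(a,q)=1}}W_1(q/D)\,\phi\big(P^4(\al-a/q)\big)(1-\nu(q)).$$

\section{Treatment of the minor arcs}\label{s:min}

\begin{lem}\label{S1}
We have $\Sigma_1\lesssim P^{n-4.02}$.
\end{lem}

\begin{proof}
The moduli $q<DP^{-\ve}$ contribute a negligible amount. To the others we apply Proposition \ref{vdc}(iii). The square-full part $c_0$ of $q$ satisfies $\sum_{q\le D}c_0^{1/2}\lesssim D$. Hence $\Sigma_1\lesssim P^{n/2}D^{n/6-1/2}=P^{n-4.02}$.
\end{proof}

For $\Sigma_2$ we need one bound that has no exceptional set.

\begin{lem}\label{univ}
If $\mu_{P^4}(\al)\ge P^{7/4}$, then $S(\al)\lesssim P^{n-2.3}$.
\end{lem}

\begin{proof}
Take $M=P^4$, $L=P^{4/5}$ and $Q=2P^{12/5}$. For each prime $\ell\in(L,2L]$, Minkowski's theorem gives a non-zero $(q,a)$ of norm at most $Q$ with $\ell\mid q$. Since $\gcd(q,a)\le QP^{-7/4}<\ell$, we may take this vector to be primitive. We obtain $\gg L/\log P$ distinct primitive vectors in this way.

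By \eqref{prim}, only $O(LP^{-\ve})$ of them have $|q|\le QP^{-\ve}$. Likewise, only $O(LP^{-\ve/2}+P^{8/15})$ have $q$ divisible by a cube-full number in $(P^\ve,Q/L]$. Apply Proposition \ref{vdc}(i), with $\eta=1/5$ and $\rho=0$, to one of the remaining vectors.
\end{proof}

\begin{lem}\label{S2}
We have $\Sigma_2\lesssim P^{n-4.002}$.
\end{lem}

\begin{proof}
We first take $M=P^4$ and $Q=D$ in \S\ref{s:app}, so that $J=P^\Delta$. The weight in $E(\al)$ has the form in Lemma \ref{sieve}, with $\Phi(x,y)=W_1(x)\phi(y/x)$ for $x>0$ and $\Phi=0$ for $x\le0$. This function is smooth.

If $\mu_M(\al)\le M/(4D)$, then by \eqref{det} only a shortest vector can contribute to $E(\al)$, and $E(\al)$ is negligible. It therefore suffices to integrate over one set $\cA=\cA_{P^4}(N)$ with $M/(4D)\le N\le P^2$. Write $N=P^{2-\gamma/2}$, so that $0\le\gamma\le\Delta+\ve$. We have $E\lesssim J^{-1}(|\mathcal D|+\mathcal R_2(\,\cdot\,;J))$. Thus \eqref{prim}, Lemma \ref{sieve} with $k=1$, and Lemma \ref{full} give
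\begin{equation}\label{E}
E(\al)\lesssim1,\qquad\int_\cA|E|^2\lesssim P^{-\gamma-\Delta}.
\end{equation}

\emph{Mean square estimates.} Let $\gamma+\ve\le\delta\le\Delta+2\ve$. Apply Proposition \ref{approx} with
$$M=P^4,\qquad Q=P^{2+\delta/2},\qquad L=Q^{11/34}=P^{1-\eta},\qquad k=2,$$
so that $J=P^\delta$ and $\eta=(24-11\delta)/68$. Let $\mathcal G_\delta\subset\cA$ be the set of non-exceptional $\al$. Each of its points has $\gtrsim J$ approximations to which Proposition \ref{vdc}(ii) applies. Therefore
$$\meas(\cA\setminus\mathcal G_\delta)\lesssim P^{-\gamma-2\delta},\qquad\int_{\mathcal G_\delta}|S|^2\lesssim\frac1J\cdot\frac Q{P^4}\cdot\frac QLP^{2n-n\eta}=P^{2n-m(\delta)},$$
where $m(\delta)=1+22\eta=(298-121\delta)/34$.

Choose $\gamma+\ve=\delta_0\le\dots\le\delta_t=\Delta+2\ve$, with steps at most $\ve$ and $t=O_\ve(1)$. By Cauchy's inequality and \eqref{E}, the square of $\int|SE|$ is $\lesssim P^{2n-m(\gamma)-\gamma-\Delta}$ over $\mathcal G_{\delta_0}$, and $\lesssim P^{2n-m(\delta_i)-2\delta_i}$ over $\mathcal G_{\delta_i}\setminus\mathcal G_{\delta_{i-1}}$. Both $m(\delta)+\delta$ and $m(\delta)+2\delta$ are decreasing, and
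$$m(\Delta)+2\Delta=8.004 .$$
So these sets contribute $\lesssim P^{n-4.002}$. The rest of $\cA$ is a set $\cA'$ of measure $\lesssim P^{-\gamma-2\Delta}$.

\emph{Pointwise estimates.} Put $\delta'=\max\{2/5,\gamma+\ve\}$, and let $\delta'\le\delta\le3/4$. We claim that there is a set $\mathcal H_\delta\subset\cA$ with
\begin{equation}\label{H}
\meas(\cA\setminus\mathcal H_\delta)\lesssim P^{-12\delta/5},\qquad S(\al)\lesssim P^{n-23(2-\delta)/12}\quad(\al\in\mathcal H_\delta).
\end{equation}
To see this we combine Propositions \ref{approx} and \ref{vdc}(i), taking
$$\eta=\frac{2-\delta}6,\qquad M=P^{4-\rho},\qquad Q=P^{2+\delta/2-\rho},\qquad L=P^{1-\eta-\rho}.$$
Then $Q/L=P^{2-2\eta}$, $M/Q=P^{2-\delta/2}$ and $J=P^{\delta-\rho}\le LP^{-1/24}$.

If $\gamma\ge2\delta/5$ we take $\rho=0$ and $k=2$. The exceptional set has measure $\lesssim P^{-\gamma-2\delta}$, as required. If $\gamma<2\delta/5$ we take $\rho=\delta/5$ and $k=3$, so that $L^6=M$. For $\al\in\cA$ we have $\mu_M(\al)>P^{-\rho}N\ge P^{2-2\delta/5}$. Hence $\cA$ is covered by $O(\log P)$ sets $\cA_M(N')$ to which Proposition \ref{approx} applies. The exceptional set has measure $\lesssim J^{-3}=P^{-12\delta/5}$. This proves \eqref{H}.

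Now let $\delta$ run from $\delta'$ to $3/4$ in steps of at most $\ve$, and use $E\lesssim1$. The set $\cA'\cap\mathcal H_{\delta'}$ contributes $\lesssim P^{n-4.04}$, since
$$\tfrac{23}{12}(2-\delta')+\gamma+2\Delta\ge4.04 .$$
At each later step the new points contribute $\lesssim P^{n-4.02}$, since
$$\tfrac{23}{12}(2-\delta)+\tfrac{12}5\delta\ge4.02\qquad(\delta\ge2/5).$$
What remains has measure $\lesssim P^{-1.8}$, and contributes $\lesssim P^{n-4.1}$ by Lemma \ref{univ}.
\end{proof}

\section{Treatment of the major arcs}\label{s:maj}

We return to general $n$. By the reduction in \S\ref{s:over}, Proposition \ref{direct} and Lemmas \ref{S1} and \ref{S2} remain valid as stated.

\begin{proof}[Proof of Theorem \ref{t2}]
Put $Z=1+P^4|z|$. For $q\le P$, splitting $x$ into classes modulo $q$ and comparing sums with integrals gives
\begin{equation}\label{maj}
T(q,z)=P^nA(q)I(P^4z)+O(q^2ZP^{n-1}).
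\end{equation}
We compare this twice with Proposition \ref{direct}. First take $z=0$, $P=R^5$ and a weight with non-zero integral. Then take $q=1$, $P=|\gamma|^5$ and $z=\gamma P^{-4}$. For small $\ve$ we obtain
\begin{equation}\label{tails}
\sum_{R\le q<2R}|A(q)|\ll R^{-1/40},\qquad I(\gamma)\ll(1+|\gamma|)^{-1-1/40}.
\end{equation}
Hence $\mathfrak S$ and $\mathfrak I$ converge absolutely.

By \eqref{pq} we may restrict $\Sigma_3$ to the range $qZ\lesssim P^4/D=P^{1.756}$. Decompose $q$ and $Z$ dyadically. By Proposition \ref{direct}, the part with $\max\{q,P^4|z|\}>P^{1/10}$ is
$$\lesssim P^{n-4}(P^{-1/20}+P^{-1/360}).$$
In the remaining part we have $p_q(z)=1+O(P^{-1})$. Now \eqref{maj} and \eqref{tails} give
$$\Sigma_3=\mathfrak S\mathfrak IP^{n-4}+O(P^{n-4-1/400}).$$
The theorem follows from \eqref{split} and Lemmas \ref{S1} and \ref{S2}, on taking $\ve$ small enough.
\end{proof}

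\begin{proof}[Proof of Theorem \ref{t1}]
Since $I$ is integrable, Fourier inversion gives
$$\mathfrak I=\lim_{t\to0}\frac1{2t}\int_{|F(x)|\le t}w(x)\,dx .$$
Thus $\mathfrak I=\int w\,d\mu$ for a positive Radon measure $\mu$ that is homogeneous of degree $n-4$. It gives positive mass to every neighbourhood of a non-singular real zero of $F$. By homogeneity it gives no mass to the boundary of $[-1,1]^n$. The series $\mathfrak S$ is an absolutely convergent product of $p$-adic densities. By Hensel's lemma it is positive if $f$ has a non-singular zero in $\Z_p^n$ for every $p$.

Take $f=F$, and approximate the indicator function of $[-1,1]^n$ from above and below by smooth weights. Theorem \ref{t2} and M\"obius inversion give the asymptotic formula for $N_X(P)$, with
$$c_X=\frac{\mathfrak S\,\mu([-1,1]^n)}{2\zeta(n-4)}.$$
This is positive if $\Xns(\A_\Q)\ne\emptyset$.

Finally, represent a point of $\Xns(\A_\Q)$ by vectors $x_\infty\in\R^n$ and $x_p\in\Z_p^n$. Given a positive integer $K$, choose $y\in\Z^n$ with $y\equiv x_p\bmod K\Z_p$ for all $p\mid K$. Then $f(x)=F(y+Kx)$ has a non-singular zero in every $\Z_p^n$. Apply Theorem \ref{t2} with a weight $w\ge0$ that is positive at $x_\infty$ and supported close to it. For large $P$ this yields zeros $y+Kx$ of $F$ that approximate the given point at the real place and modulo $K$. Hence $\Xns(\Q)$ is dense in $\Xns(\A_\Q)$.
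\end{proof}

\end{document}
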